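# Exact Noise Thresholds for Quantum Key Distribution with Two-Way Communication

Claude

*Autonomous unpublished manuscript*

## Abstract

The BB84 and six-state protocols tolerate more noise when their classical post-processing is interactive. Building on work of Gottesman and Lo, Chau showed in 2002 that a secret key can be extracted at every bit error rate below $1/5$ for BB84, and below $(5-\sqrt5)/10\approx27.6\%$ for the six-state protocol.

The upper bounds known for arbitrary two-way post-processing are $1/4$ and $1/3$. Several restricted families of protocols are known to stop at Chau's values, and these values have been conjectured to be optimal.

We prove this conjecture. At or above Chau's error rates there is an attack under which no two-way post-processing produces even one secret bit. At distance $\varepsilon$ below them, we show that the key rate lies between $2^{-O(\log^2(1/\varepsilon))}$ and $O(\varepsilon^2)$, where the standard analyses give a rate exponentially small in $1/\varepsilon$. Our lower bound on the rate follows the *local polarization* method of Błasiok, Guruswami, Nakkiran, Rudra and Sudan: we isolate conditions on a single step, verify them with short entropic arguments, and show that they control the whole process. For the upper bounds, the key statement is that a pair of pure states with overlap $m$ is at least as informative as an erasure channel with erasure probability $m^2$, in the presence of arbitrary quantum side information.

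## 1 Introduction

Quantum key distribution, introduced by Bennett and Brassard [BB84], lets Alice and Bob create a secret key over a channel controlled by an eavesdropper, Eve. Alice sends random bits, each encoded in one of two conjugate bases (BB84) or one of three (the six-state protocol [Bru98]). Bob measures each qubit in a random basis, the bases are announced, and the rest of the protocol is classical. The *threshold* is the supremum of the bit error rates $Q$ at which a key can be extracted. Shor and Preskill [SP00] reached 11% for BB84 with one-way post-processing. Gottesman and Lo [GL03] used two-way communication to reach 18.9% for BB84 and 26.4% for the six-state protocol. Chau [Cha02] raised these values to $1/5$ and $(5-\sqrt5)/10$.

In the other direction, intercept-and-resend attacks rule out a key at error rates $1/4$ and $1/3$ [GL03]. Later work suggested that Chau's values are the truth. Bae and Acín [BA07] showed that repetition-based advantage distillation followed by one-way processing cannot pass them. Myhr, Renes, Doherty and Lütkenhaus [MRDL09] studied more general codes through symmetric extensions. Khatri and Lütkenhaus [KL17] gave numerical evidence that no key exists in the gap. To our knowledge, no argument covering all two-way protocols was available.

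This work closes the gap. Our lower bound on the key rate uses the fact that the basic steps of Gottesman and Lo are versions of the two branches of Arıkan's polar transform [Arı09]. Błasiok et al. [BGNRS22] showed that the long-run behavior of that transform is governed by crude conditions on one step, provided that the conditions hold under arbitrary side information. We look for such conditions below the threshold. For the upper bounds, we compare Eve with an erasure channel. Table 1 summarizes the argument.

| Local condition | Verified in | Local to global | Consequence |
|---|---|---|---|
| Domination by Eve of an erasure channel | Theorem 1.7 | Theorem 1.4 | No key at or above the threshold |
| Amplification by Arıkan's steps | Theorem 1.8 | Theorem 1.6 | Quasi-polynomial rate below it |

*Table 1: The two halves of the proof.*

### 1.1 Key distillation from pure sources

A *source* gives bits $X$ and $Y$ to Alice and Bob, and gives Eve a finite-dimensional system $E$ in a state $\rho_{XY}$. A *protocol* starts from $n$ independent copies of the source. The parties use private coins and any finite number of rounds of authenticated public discussion. We write $T$ for the transcript and $K_A,K_B$ for the outputs. The *key rate* is the supremum of the $R$ for which there are protocols with $\lfloor Rn\rfloor$-bit outputs that are within trace distance $o(1)$ of a common uniform string independent of $(E^n,T)$.

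The attacks we need have the following form.

**Definition 1.1 (Pure Source).** In a *pure source*, $X$ is uniform and there is a finite-valued *flag* $\omega$, independent of $X$, that determines the noise bit $N=X\oplus Y$. Eve holds $\omega$ and a pure state $\psi_{\omega,X}$. The *error odds* and the *ambiguity* are
$$\theta=\frac{\Pr[N=1]}{\Pr[N=0]},\qquad z=\mathbb E\big[\,|\langle\psi_{\omega,0}|\psi_{\omega,1}\rangle|^2\ \big|\ N=0\big].$$
We assume $\theta\le1$, which Bob can arrange by flipping his bit.

**Definition 1.2 ($(\theta,z)$-Source).** A source is a *$(\theta,z)$-source* if it is obtained from a pure source with parameters $(\theta,z)$ by applying a quantum channel to Eve's system.

Thus $\theta$ measures Bob's errors and $z$ measures Eve's uncertainty. We will show that a pure source yields a key exactly when $z>\theta$.

### 1.2 Results I: Local to global domination and amplification

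To bound the key rate from above, we would like to replace Eve by a weaker classical observer. The obvious way is to measure her system. This cannot work in the gap, because key agreement against an Eve who measures each signal separately is possible well beyond Chau's values [GW99]. We therefore ask only that the observer be less informative than Eve, whatever else is known.

**Definition 1.3 (Local Domination).** Let $(\rho_w)$ and $(\tau_w)$ be families of states indexed by the same finite set. We say that $\rho$ *locally dominates* $\tau$ if, for all positive semidefinite operators $A_w,B_w$ on any finite-dimensional auxiliary system,
$$D\Big(\sum_wA_w\otimes\rho_w\,\Big\|\,\sum_wB_w\otimes\rho_w\Big)\ \ge\ D\Big(\sum_wA_w\otimes\tau_w\,\Big\|\,\sum_wB_w\otimes\tau_w\Big).$$

A classical channel $(x,y)\mapsto J$ is regarded as a family of diagonal states.

**Theorem 1.4 (Local vs. Global Domination).** *Consider $n$ independent sources, not necessarily identical. Suppose that Eve's states in the $i$-th source locally dominate a classical channel $(X_i,Y_i)\mapsto J_i$. Then every protocol satisfies*
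$$H(K_A\mid E^n,T)\ \le\ H(K_A\mid K_B,T)+\sum_{i=1}^nI(X_i;Y_i\mid J_i).$$
*If the sum is zero, the inequality also holds conditioned on each value of $T$.*

To bound the key rate from below, we steer the pair $(\theta,z)$ to a region where one-way methods work. The *gap* of a pair is $g=\ln(z/\theta)$. Squaring both coordinates doubles the gap, but it drives $z$ toward zero, and the key rate falls with $z$. So we also need a step that restores $z$ without spending much of the gap.

**Definition 1.5 (Local Amplification).** Two maps $T_+,T_-$ on pairs $0<\theta<z\le1$ are *locally amplifying* if the following hold.

1. **(Suction)** $T_+(\theta,z)=(\theta^2,z^2)$.
2. **(Recovery)** If $z\le1/5$, then $(\theta',z')=T_-(\theta,z)$ has $\frac32z\le z'\le2z$ and gap $g'\ge g-2z$.

**Theorem 1.6 (Local vs. Global Amplification).** *Let $T_+,T_-$ be locally amplifying. Suppose $(\theta,z)$ has gap $g\in(0,1/2]$ and $g\le z\le e^{-g}$. Then some sequence of $O(\log^2(1/g))$ applications of $T_+$ and $T_-$ leads to a pair with $z\ge1/13$ and $\theta\le e^{-10}$.*

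Theorems 1.4 and 1.6 are proved in Section 3.

### 1.3 Results II: Local properties of pure sources

For $\lambda\in[0,1]$, let $\mathrm{Er}_\lambda$ be the following classical channel on inputs $(x,y)$. If $x\ne y$, it outputs $\bot$. If $x=y$, it outputs $\bot$ with probability $\lambda$ and $x$ otherwise.

**Theorem 1.7 (Local domination for pure sources).** *In a pure source with ambiguity $z$, Eve's states locally dominate $\mathrm{Er}_\lambda$ for every $\lambda\ge z$.*

Next we define Arıkan's two steps on a pair of independent copies of a source.

- **Plus step.** Alice announces $X_1\oplus X_2$, and Bob announces whether it equals $Y_1\oplus Y_2$. If so, they keep $(X_1,Y_1)$. Otherwise they discard both copies.
- **Minus step.** They keep $(X_1\oplus X_2,\,Y_1\oplus Y_2)$, with no communication.

**Theorem 1.8 (Local amplification for pure sources).** *The plus step succeeds with probability at least $1/2$. The two steps turn $(\theta,z)$-sources into $T_+(\theta,z)$-sources and $T_-(\theta,z)$-sources respectively, where*
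$$T_+(\theta,z)=(\theta^2,z^2),\qquad T_-(\theta,z)=\Big(\frac{2\theta}{1+\theta^2},\ \frac{2z(1-z)}{1+\theta^2}\Big).$$
*These maps are locally amplifying.*

Theorems 1.7 and 1.8 are proved in Section 4.

### 1.4 Implications for quantum key distribution

Combining the local and global statements gives a complete criterion for pure sources.

**Theorem 1.9 (Threshold for pure sources).** *A pure source has positive key rate if and only if $z>\theta$. More precisely:*

1. *If $z\le\theta$, then every protocol has $H(K_A\mid E^n,T=t)\le H(K_A\mid K_B,T=t)$ for every transcript $t$.*
2. *If $z>\theta$, the key rate is at most $(z-\theta)^2/(z+\theta)$.*
3. *If $\theta\ge\Delta$ and $z\ge\theta+\Delta$ for some $\Delta>0$, then every $(\theta,z)$-source has key rate at least $2^{-O(\log^2(1/\Delta))}$. The protocol depends only on $\theta$ and $\Delta$.*

In a *Pauli attack*, Eve applies the same Pauli channel to every qubit and keeps its environment. Let $Q^*=1/5$ for BB84 and $Q^*=(5-\sqrt5)/10$ for the six-state protocol.

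**Theorem 1.10 (Exact thresholds for BB84 and the six-state protocol).**

1. *There is an absolute constant $\delta_0>0$ with the following property. For every $Q\in[Q^*,1/2]$, there is a Pauli attack with error rate $Q$ in each basis under which no post-processing yields a secret bit. For any number of signals, and conditioned on any event determined by the transcript, a one-bit output is at trace distance at least $\delta_0$ from an ideal key.*
2. *Let $Q=Q^*-\varepsilon$ with $0<\varepsilon\le1/10$. The key rate against Pauli attacks with error rate $Q$ in each basis is at least $2^{-O(\log^2(1/\varepsilon))}$ and at most $O(\varepsilon^2)$.*

Chau [Cha02] proved security against general attacks for every $Q<Q^*$. Together with part 1, this shows that **the thresholds are exactly $1/5$ and $(5-\sqrt5)/10$.**

For $Q$ between $Q^*$ and the intercept-and-resend bounds, our attacks preserve entanglement. Parties who could process their qubits coherently would still obtain a key there. The obstruction is therefore specific to measuring first, as the "bound secrecy" conjecture of [KL17] predicts.

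### 1.5 Comparison with previous analyses

**Local conditions.** Definition 1.3 states a one-step entropy inequality under arbitrary side information, so that it can be iterated. It resembles the definition of matrix polarization in [BGNRS22] in this respect. We take from that work the idea that coarse one-step estimates for Arıkan's transform give quantitative convergence, which is the plan of Section 3.2. We do not invoke their theorem itself, since our path through the transform is chosen rather than random.

**Replacing Eve by a less informative observer.** The bound $I(X;Y\mid J)$ on classical key rates is due to Maurer [Mau93] and to Ahlswede and Csiszár [AC93]. Maurer and Wolf [MW99] optimized it over degraded versions of Eve. Gohari, Günlü and Kramer [GGK20] used the weaker "less noisy" order of Körner and Marton [KM77] in place of degradation. Quantum versions of that order are studied in [HRS22]. Theorem 1.4 is the quantum form of this argument, and its proof is standard. The condition $z>\theta$ is also the known threshold for a classical erasure eavesdropper [MW99, Hol05].

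**The entropic lemma.** The main new ingredient is Lemma 4.1. Unambiguous discrimination of two pure states with overlap $m$ fails with probability at least $m$. So no measurement simulates an erasure channel with erasure probability $m^2$ when $0<m<1$. We show that the states dominate this channel nonetheless. The proof uses a finite-dimensional form of Kosaki's variational formula [Kos86], with a trial operator that does not come from a measurement.

**Rates near the threshold.** The plus step is Maurer's advantage distillation [Mau93] and the B step of [GL03]. The minus step is a two-bit version of their P step, and its action on pure states appears in Renes's quantum belief propagation [Ren17]. The analyses that reach $Q^*$ do all of their plus steps first. They merge $\Omega(1/\varepsilon)$ signals into one bit, about which Eve is exponentially sure, so the rate they certify is $2^{-\Omega(1/\varepsilon)}$. We interleave the two steps to keep Eve's uncertainty polynomially large.

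**Entangled states without key.** A recent preprint [OAI26] constructs an entangled state in local dimension ten that has no distillable key even under joint quantum processing. Our result concerns measured two-qubit states, and the two are independent.

**Limitations.** We treat the protocols as usually defined: qubits are measured individually and the bases are made public. Variants that keep the bases secret are not covered. The lower bound in Theorem 1.10(2) is stated for Pauli attacks. Reductions from general attacks to these are standard [KGR05, Ren05], and we do not revisit them. Finally, our lower bound is quasi-polynomial, and we do not prove a polynomial one.

### 1.6 Organization of the rest of this paper

Section 2 fixes notation. Section 3 proves the two local-to-global theorems. Section 4 verifies the local conditions, assuming an entropic lemma that is proved in Section 5. Section 6 derives Theorems 1.9 and 1.10.

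## 2 Preliminaries and Notation

### 2.1 Notation

Entropies are in bits, and $h$ is the binary entropy function. We use the standard bounds
$$\frac{m^2}{2\ln2}\ \le\ 1-h\Big(\frac{1-m}{2}\Big)\ \le\ m^2\qquad(0\le m\le1).\tag{1}$$
We identify a unit vector $\psi$ with the projector $|\psi\rangle\langle\psi|$ when it appears as a state.

For positive semidefinite $A$ and $B$, let $D(A\|B)=\operatorname{tr}A(\log A-\log B)$. This is $+\infty$ unless the support of $A$ lies in that of $B$. The function $D$ is homogeneous and additive over direct sums, and it does not increase under quantum channels.

### 2.2 Information theory preliminaries

**Fact 2.1 ([Mau93, AC93]).** *Let $\mathsf A$ and $\mathsf B$ be the parties' initial data, including their coins, and let $J$ be any classical variable jointly distributed with them. Then $I(\mathsf A;\mathsf B\mid J,T)\le I(\mathsf A;\mathsf B\mid J)$.*

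*Proof.* Suppose a message $M$ is a function of $\mathsf A$ and the earlier transcript $T'$. Then
$$I(\mathsf A;\mathsf B\mid J,T',M)\le I(\mathsf A,M;\mathsf B\mid J,T')=I(\mathsf A;\mathsf B\mid J,T').$$
Bob's messages are handled symmetrically, and the claim follows by induction. ∎

**Fact 2.2 ([DW05, Ren05]).** *Every rate below $H(X\mid E)-H(X\mid Y)$ is achievable by one-way error correction and hashing. The protocol needs only the distribution of $(X,Y)$ and a lower bound on $H(X\mid E)$.*

**Fact 2.3 (Fano's inequality and continuity [Win16]).** *There is a function $\eta$ with $\eta(\delta)\to0$ as $\delta\to0$ such that the following holds. If $\ell$-bit outputs, $\ell\ge1$, are within trace distance $\delta$ of an ideal key, then*
$$H(K_A\mid K_B,T)\le\eta(\delta)\,\ell\qquad\text{and}\qquad H(K_A\mid E^n,T)\ge(1-\eta(\delta))\,\ell .$$

We will also lower the ambiguity at will.

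**Proposition 2.4.** *A $(\theta,z)$-source is also a $(\theta,z')$-source whenever $0\le z'<z$.*

*Proof.* In the underlying pure source, toss an independent coin with bias $1-z'/z$ and add it to the flag. When it comes up heads, also give Eve the state $|X\rangle$. The result is a pure source with ambiguity $z'$, and Eve can discard the additions. ∎

## 3 Local to global

### 3.1 Global domination

We first show that local domination extends to many copies, however the inputs are correlated.

**Lemma 3.1.** *Let $K,W_1,\dots,W_n$ be finite-valued random variables with any joint distribution. Given these variables, generate $E_i$ in state $\rho^{(i)}_{W_i}$ and $J_i$ in state $\tau^{(i)}_{W_i}$, all independently. If each $\rho^{(i)}$ locally dominates $\tau^{(i)}$, then $I(K;E^n)\ge I(K;J^n)$.*

*Proof.* Fix $i$ and let $R=(E_1,\dots,E_{i-1},J_{i+1},\dots,J_n)$. Let $A^k_w$ be $\Pr[W_i=w\mid K=k]$ times the state of $R$ given $K=k$ and $W_i=w$. Let $B_w=\sum_k\Pr[K=k]A_w^k$. Given $W_i$, the system $E_i$ is independent of $(K,R)$. Therefore
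$$I(K;R,E_i)=\sum_k\Pr[K=k]\;D\Big(\sum_wA^k_w\otimes\rho^{(i)}_w\,\Big\|\,\sum_wB_w\otimes\rho^{(i)}_w\Big).$$
The same formula holds for $J_i$ with $\tau^{(i)}$ in place of $\rho^{(i)}$. Definition 1.3 gives $I(K;R,E_i)\ge I(K;R,J_i)$. Chaining these inequalities over $i=1,\dots,n$ proves the lemma. ∎

*Proof of Theorem 1.4.* Put $W_i=(X_i,Y_i)$, and generate $J_i$ from $W_i$ with fresh randomness. The protocol touches neither $E^n$ nor $J^n$, so given $W^n$ they are independent of $(T,K_A,K_B)$. We may thus apply Lemma 3.1 to the distribution of $(K_A,W^n)$ conditioned on $T=t$. This gives
$$\begin{aligned}H(K_A\mid E^n,T=t)&\le H(K_A\mid J^n,T=t)\\&\le H(K_A\mid K_B,T=t)+I(K_A;K_B\mid J^n,T=t).\end{aligned}\tag{2}$$
The outputs are functions of $(\mathsf A,T)$ and $(\mathsf B,T)$ respectively. By Fact 2.1, the average of the last term over $t$ is at most
$$I(\mathsf A;\mathsf B\mid J^n)=\sum_iI(X_i;Y_i\mid J_i).$$
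This proves the first claim. If the sum is zero, the last term of (2) vanishes for every $t$ of positive probability, which proves the second. ∎

### 3.2 Global amplification

A recovery step can cost $2z$ of the gap, so we keep $z$ at a small multiple of the gap. Call a pair *$\gamma$-balanced* if its gap is at least $\gamma$ and
$$\gamma/128<z\le\gamma/64 .$$

**Lemma 3.2.** *Let $0<\gamma\le25$. Suppose $z\le\gamma/128$ and the gap is at least $21\gamma/20$. Then at most $1+\log_{3/2}\frac{\gamma}{128z}$ applications of $T_-$ lead to a $\gamma$-balanced pair.*

*Proof.* Apply $T_-$ until $z$ exceeds $\gamma/128$. Since $\gamma/128<1/5$, the recovery condition applies at each step. The second coordinate grows by a factor between $3/2$ and $2$. This gives the bound on the number of steps and shows that the final value is at most $\gamma/64$.

The values of $z$ at which steps are taken grow geometrically and are at most $\gamma/128$. They therefore sum to at most $3\gamma/128$. So the gap falls by at most $6\gamma/128<\gamma/20$ in total, and it stays positive throughout. ∎

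**Lemma 3.3.** *Let $0<\gamma<10$. From a $\gamma$-balanced pair, at most $2+\log_{3/2}(192/\gamma)$ steps lead to a $\frac32\gamma$-balanced pair.*

*Proof.* Let $\gamma'=\frac32\gamma$ and apply $T_+$ once. The gap is now at least $2\gamma\ge21\gamma'/20$, and
$$(\gamma/128)^2<z\le(\gamma/64)^2\le\gamma'/128 .$$
Apply Lemma 3.2 with $\gamma'$, noting that $\gamma'/(128z)\le192/\gamma$. ∎

*Proof of Theorem 1.6.* First apply $T_+$ until $z\le g/128$, where $g$ is the initial gap. At least one step is needed because $z\ge g$, so the gap becomes at least $2g$. After $j$ steps we have $z\le\exp(-2^jg)$, so $O(\log(1/g))$ steps suffice. At the end, $z>(g/128)^2$. Lemma 3.2 now gives a $g$-balanced pair in $O(\log(1/g))$ further steps.

Next apply Lemma 3.3 repeatedly until the pair is $\gamma$-balanced for some $\gamma\ge10$. This takes $O(\log(1/g))$ rounds of $O(\log(1/g))$ steps each. The final pair has $z>10/128>1/13$ and $\theta\le ze^{-10}\le e^{-10}$. ∎

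## 4 Pure sources and their local properties

### 4.1 The entropic lemma

The following inequality is proved in Section 5.

**Lemma 4.1 (Pure states dominate erasures).** *Let $\psi_0,\psi_1$ be unit vectors and let $\lambda=|\langle\psi_0|\psi_1\rangle|^2$. For all positive semidefinite $A_0,A_1,B_0,B_1$ on a finite-dimensional space,*
$$D\Big(\sum_xA_x\otimes\psi_x\,\Big\|\,\sum_xB_x\otimes\psi_x\Big)\ \ge\ (1-\lambda)\sum_xD(A_x\|B_x)+\lambda\,D(A_0+A_1\|B_0+B_1).$$

### 4.2 Local domination

*Proof of Theorem 1.7.* On input $(x,y)$, Eve's state is
$$\rho_{xy}=\sum_\omega\Pr[\omega\mid N=x\oplus y]\ |\omega\rangle\langle\omega|\otimes\psi_{\omega,x}.$$
Given operators $A_{xy}$ and $B_{xy}$, write $A_==A_{00}+A_{11}$ and $A_{\ne}=A_{01}+A_{10}$, and likewise for $B$.

The left side of Definition 1.3 splits as a sum over flags. A flag with $N=0$ involves only the inputs $00$ and $11$, and we apply Lemma 4.1 to it. A flag with $N=1$ involves only $01$ and $10$, and we trace out its pure state. Averaging over flags, the left side is at least
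$$(1-z)\sum_xD(A_{xx}\|B_{xx})+z\,D(A_=\|B_=)+D(A_{\ne}\|B_{\ne}).\tag{3}$$

Expression (3) is exactly the relative entropy at the output of the following classical channel. If $x\ne y$, it outputs "!". If $x=y$, it outputs "?" with probability $z$ and $x$ otherwise.

For $\lambda\ge z$, the channel $\mathrm{Er}_\lambda$ is a post-processing of this one. We send both "!" and "?" to $\bot$, and if $z<1$ we send each bit to $\bot$ with probability $(\lambda-z)/(1-z)$. Monotonicity of $D$ completes the proof. ∎

### 4.3 Local amplification

*Proof of Theorem 1.8.* Channels on Eve's systems commute with both steps, so we may start from a pure source. Write $m_i$ for the absolute value of the overlap under the flag $\omega_i$.

*The plus step.* The step succeeds exactly when $N_1=N_2$, which has probability at least $1/2$. Given success, the error odds are $\theta^2$. Let $u=X_1\oplus X_2$ be the announced bit. Then $X_1$ is uniform and independent of the new flag $(\omega_1,\omega_2,u)$, and Eve holds
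$$\psi_{\omega_1,X_1}\otimes\psi_{\omega_2,X_1\oplus u}.$$
These two states have overlap $m_1m_2$ in absolute value. The output has no error exactly when $N_1=N_2=0$, so its ambiguity is $z^2$.

*The minus step.* The new error odds are $2\theta/(1+\theta^2)$. Fix the flags. Up to global phases and a flag-dependent isometry,
$$\psi_{\omega_i,x}=\sum_{f\in\{0,1\}}\sqrt{\frac{1+(-1)^fm_i}{2}}\ (-1)^{fx}\,|f\rangle .$$
Let $K=X_1\oplus X_2$. In the product state, the basis vector $|f_1f_2\rangle$ has sign $(-1)^{f_1K+(f_1+f_2)X_2}$. The bit $X_2$ is uniform given $K$, so averaging over it makes $s=f_1\oplus f_2$ classical. We add $s$ to the flag.

The two values of $s$ have probabilities $(1\pm m_1m_2)/2$, independently of $K$. Given $s$, Eve's states for $K=0$ and $K=1$ are pure, with overlap $|m_1\pm m_2|/(1\pm m_1m_2)$. So the output is a pure source. Put $a=m_1^2$ and $b=m_2^2$. If $ab<1$, the mean squared overlap is
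$$\frac{(m_1+m_2)^2}{2(1+m_1m_2)}+\frac{(m_1-m_2)^2}{2(1-m_1m_2)}=\frac{a+b-2ab}{1-ab}\ \ge\ a+b-2ab .$$
If $ab=1$, the mean squared overlap is $1$ and the same lower bound holds.

Given that the output has no error, the event $N_1=N_2=0$ has probability $1/(1+\theta^2)$. On this event, $a$ and $b$ are independent with mean $z$. Hence the ambiguity is at least $2z(1-z)/(1+\theta^2)$, and Proposition 2.4 lowers it to exactly this value.

*The local conditions.* Suction is immediate. For recovery, let $\theta<z\le1/5$. Then
$$\frac{z'}{z}=\frac{2(1-z)}{1+\theta^2}\in\Big[\frac32,\,2\Big]\qquad\text{and}\qquad g'=g+\ln(1-z)\ge g-2z .\qquad∎$$

## 5 Proof of the Entropic Lemma

We first write relative entropy as an integral of quadratic minimization problems. We then turn minimizers for the erasure channel into a trial operator for the pure states. In this section $D$ is measured in nats.

### 5.1 A variational formula

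For $s>0$, define
$$P_s(A,B)=\min_M\Big\{\operatorname{tr}\big[(I-M)A(I-M)^\dagger\big]+s\operatorname{tr}\big[M^\dagger BM\big]\Big\},$$
where $M$ ranges over all operators on the underlying space.

**Lemma 5.1 (cf. [Kos86]).** *For positive semidefinite $A$ and $B$,*
$$D(A\|B)=\int_0^\infty\Big(\frac{\operatorname{tr}A}{1+s}-\frac{P_s(A,B)}{s}\Big)\,ds .$$

*Proof.* Let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $A$ and $B$, with eigenvalues $a_i$ and $b_j$. Put $c_{ji}=\langle v_j|u_i\rangle$ and $M_{ji}=\langle v_j|M|u_i\rangle$. The objective equals
$$\sum_{i,j}\Big(a_i|c_{ji}-M_{ji}|^2+s\,b_j|M_{ji}|^2\Big).$$
Minimizing each entry separately gives
$$P_s(A,B)=\sum_{i,j:\,a_i>0}|c_{ji}|^2\,\frac{s\,a_ib_j}{a_i+sb_j}.$$
For $a>0$ and $b\ge0$, we have
$$\int_0^\infty\Big(\frac a{1+s}-\frac{ab}{a+sb}\Big)\,ds=a\ln\frac ab,$$
where both sides are $+\infty$ if $b=0$. Sum this identity with weights $|c_{ji}|^2$. The lemma follows because $\sum_j|c_{ji}|^2=1$ and $D(A\|B)=\sum_{i,j}|c_{ji}|^2a_i\ln(a_i/b_j)$. ∎

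### 5.2 Lifting the minimizers

*Proof of Lemma 4.1.* If $\lambda=1$, the two sides are equal. Otherwise, let $\Pi_x$ be the projector onto the line in $\operatorname{span}\{\psi_0,\psi_1\}$ that is orthogonal to $\psi_{1-x}$. Then
$$\Pi_{1-x}\psi_x=0,\qquad\|\Pi_x\psi_x\|^2=1-\lambda,\qquad\|(I-\Pi_x)\psi_x\|^2=\lambda .$$
For a triple $\mathbf M=(M_0,M_1,M_\bot)$ of operators on the auxiliary space, define
$$L(\mathbf M)=M_\bot\otimes I+(M_0-M_\bot)\otimes\Pi_0+(M_1-M_\bot)\otimes\Pi_1 .$$
The map $L$ is linear, commutes with taking adjoints, and sends $(I,I,I)$ to the identity. It need not be positive, since $\Pi_0+\Pi_1$ can exceed $I$.

However, only one of the two projectors acts on each $\psi_x$. For every vector $v$,
$$L(\mathbf M)(v\otimes\psi_x)=M_xv\otimes\Pi_x\psi_x+M_\bot v\otimes(I-\Pi_x)\psi_x ,$$
and the two terms are orthogonal. Decomposing a positive semidefinite $C$ into rank-one terms, we obtain
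$$\operatorname{tr}\big[L(\mathbf M)(C\otimes\psi_x)L(\mathbf M)^\dagger\big]=(1-\lambda)\operatorname{tr}\big[M_xCM_x^\dagger\big]+\lambda\operatorname{tr}\big[M_\bot CM_\bot^\dagger\big].\tag{4}$$

Let $\hat A=\sum_xA_x\otimes\psi_x$ and $\hat B=\sum_xB_x\otimes\psi_x$, and fix $s>0$. Choose $M_x$ to attain $P_s(A_x,B_x)$, and choose $M_\bot$ to attain $P_s(A_0+A_1,B_0+B_1)$. Use $L(\mathbf M)$ as the trial operator for $P_s(\hat A,\hat B)$.

The first term of the objective is evaluated by (4), with the triple $(I-M_0,I-M_1,I-M_\bot)$ and $C=A_x$. The second is evaluated by (4), with the triple $(M_0^\dagger,M_1^\dagger,M_\bot^\dagger)$ and $C=B_x$. Summing over $x$ gives
$$P_s(\hat A,\hat B)\ \le\ (1-\lambda)\sum_xP_s(A_x,B_x)+\lambda\,P_s(A_0+A_1,B_0+B_1).$$
The traces satisfy the corresponding equality:
$$\operatorname{tr}\hat A=(1-\lambda)\sum_x\operatorname{tr}A_x+\lambda\operatorname{tr}(A_0+A_1).$$
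Substituting both into Lemma 5.1 proves the inequality. ∎

## 6 Thresholds from local properties

### 6.1 Proof of Theorem 1.9

**Upper bounds.** Let $\lambda=\max(z,\theta)$ and let $J$ be the output of $\mathrm{Er}_\lambda$. By Theorem 1.7, Eve locally dominates this channel.

When $J$ is a bit, both $X$ and $Y$ equal it. The event $J=\bot$ has probability $(\lambda+\theta)/(1+\theta)$. Given this event, $X$ is uniform and independent of $N$, and $N=1$ with probability $\theta/(\lambda+\theta)$. So if $\lambda>0$, then by (1),
$$I(X;Y\mid J)=\frac{\lambda+\theta}{1+\theta}\Big(1-h\Big(\frac{\theta}{\lambda+\theta}\Big)\Big)\ \le\ \frac{(\lambda-\theta)^2}{\lambda+\theta}.\tag{5}$$
If $\lambda=0$, then $J\ne\bot$ always and $I(X;Y\mid J)=0$.

When $z\le\theta$ we have $I(X;Y\mid J)=0$, so part 1 follows from Theorem 1.4. Part 2 follows from (5), Theorem 1.4 and Fact 2.3.

**Lower bound.** Two equally likely pure states with overlap $m$ leave conditional entropy $1-h((1-m)/2)$. By (1) and $\Pr[N=0]\ge1/2$, every $(\theta,z)$-source therefore satisfies
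$$H(X\mid E)-H(X\mid Y)\ \ge\ \frac z3-h\Big(\frac{\theta}{1+\theta}\Big).\tag{6}$$

Assume the hypotheses of part 3, which force $\Delta\le1/2$, and put $g=\Delta/2$. Since $\theta e^g\le\theta+\Delta\le z$, Proposition 2.4 lets us replace $z$ by $\theta e^g$. The new value satisfies
$$g\le z\le(1-\Delta)e^{\Delta/2}\le e^{-g}.$$
Theorems 1.6 and 1.8 now give a sequence of $k=O(\log^2(1/\Delta))$ steps that ends in a source with $z\ge1/13$ and $\theta\le e^{-10}$. For this source, (6) is at least $1/39-h(e^{-10})>1/50$.

At each step, the parties pair up the copies that survived the previous step. The retained outputs are independent and identically distributed. They are also independent of everything Eve holds about the discarded pairs. By the law of large numbers, each step keeps asymptotically at least one output per four inputs. Fact 2.2 then gives key rate at least $4^{-k}/50$, which proves part 3.

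Finally we check the criterion. If $z\le\theta$, the rate is zero by part 1 and Fact 2.3. If $z>\theta>0$, it is positive by part 3. If $z>\theta=0$, it is positive by (6). ∎

### 6.2 Proof of Theorem 1.10

**The sources.** Consider a signal for which the two bases agree. Label the four Pauli errors by a bit flip $N$ and a phase flip $f$ relative to this basis, with probabilities $p_{Nf}$. After absorbing phases into Eve's basis, the attack is
$$|x\rangle\ \longmapsto\ \sum_{N,f}\sqrt{p_{Nf}}\,(-1)^{fx}\,|x\oplus N\rangle\,|N,f\rangle_E .$$
Once Bob measures, this is a pure source with flag $N$. Since $p_{10}+p_{11}=Q$, its parameters are
$$\theta=\frac Q{1-Q},\qquad z=\Big(\frac{1-Q-2p_{01}}{1-Q}\Big)^2.$$

If the bases disagree, then $Y$ is uniform and independent of $X$. For such a signal we take $J$ to be constant. Eve locally dominates it by monotonicity of $D$, and $I(X;Y\mid J)=0$. Since the bases are public, we may condition on them and apply Theorem 1.4 to all signals together.

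For BB84, let Eve apply $\sigma_x$ and $\sigma_z$ with probability $Q$ each, and the identity otherwise. In both bases the error rate is $Q$ and $p_{01}=Q$. Hence
$$z-\theta=\frac{(1-5Q)(1-2Q)}{(1-Q)^2}.\tag{7}$$

For the six-state protocol, let Eve apply each of the three non-identity Pauli operators with probability $Q/2$. In all three bases the error rate is $Q$ and $p_{01}=Q/2$. Hence
$$z-\theta=\frac{1-5Q+5Q^2}{(1-Q)^2}.\tag{8}$$

**Part 1.** Expressions (7) and (8) are at most zero on the respective intervals $[Q^*,1/2]$. By Section 6.1, every signal then has a locally dominated channel with $I(X;Y\mid J)=0$. Theorem 1.4 gives
$$H(K_A\mid E^n,T=t)\le H(K_A\mid K_B,T=t)$$
for every transcript $t$. Average this over the transcripts in the conditioning event. If a one-bit output were within distance $\delta$ of an ideal key, Fact 2.3 would give $1-\eta(\delta)\le\eta(\delta)$. This fails for all $\delta$ below an absolute constant $\delta_0$.

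**Part 2.** Let $Q=Q^*-\varepsilon$ with $0<\varepsilon\le1/10$. Then $\theta\ge1/10$, and the relevant one of (7) and (8) lies between $2\varepsilon$ and $O(\varepsilon)$. The upper bound $O(\varepsilon^2)$ follows from (5), Theorem 1.4 and Fact 2.3, applied to the attacks above.

For the lower bound, we must consider every Pauli attack with error rate $Q$ in each basis. In the six-state protocol, the three error rates determine the attack. In BB84, the phase-flip rate in one basis is the bit-flip rate in the other, so $p_{01}\le Q$. Since $Q<1/3$, the ambiguity is at least its value in (7).

In both cases, then, the signals with matching bases are $(\theta,z)$-sources with $z\ge\theta+\varepsilon$. Theorem 1.9(3) with $\Delta=\varepsilon$ gives a protocol that depends only on $Q$ and has rate $2^{-O(\log^2(1/\varepsilon))}$. Discarding the other signals costs only a constant factor. ∎

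## References

[AC93] R. Ahlswede and I. Csiszár. Common randomness in information theory and cryptography, I. *IEEE Trans. Inf. Theory* 39, 1993.

[Arı09] E. Arıkan. Channel polarization. *IEEE Trans. Inf. Theory* 55, 2009.

[BA07] J. Bae and A. Acín. Key distillation from quantum channels using two-way communication protocols. *Phys. Rev. A* 75, 012334, 2007.

[BB84] C. H. Bennett and G. Brassard. Quantum cryptography: public key distribution and coin tossing. *Proc. IEEE Int. Conf. on Computers, Systems and Signal Processing*, 1984.

[BGNRS22] J. Błasiok, V. Guruswami, P. Nakkiran, A. Rudra and M. Sudan. General strong polarization. *J. ACM* 69, 2022.

[Bru98] D. Bruß. Optimal eavesdropping in quantum cryptography with six states. *Phys. Rev. Lett.* 81, 3018, 1998.

[Cha02] H. F. Chau. Practical scheme to share a secret key through a quantum channel with a 27.6% bit error rate. *Phys. Rev. A* 66, 060302, 2002.

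[DW05] I. Devetak and A. Winter. Distillation of secret key and entanglement from quantum states. *Proc. R. Soc. A* 461, 2005.

[GGK20] A. Gohari, O. Günlü and G. Kramer. Coding for positive rate in the source model key agreement problem. *IEEE Trans. Inf. Theory* 66, 2020.

[GL03] D. Gottesman and H.-K. Lo. Proof of security of quantum key distribution with two-way classical communications. *IEEE Trans. Inf. Theory* 49, 2003.

[GW99] N. Gisin and S. Wolf. Quantum cryptography on noisy channels: quantum versus classical key-agreement protocols. *Phys. Rev. Lett.* 83, 4200, 1999.

[Hol05] T. Holenstein. Key agreement from weak bit agreement. *STOC*, 2005.

[HRS22] C. Hirche, C. Rouzé and D. Stilck França. On contraction coefficients, partial orders and approximation of capacities for quantum channels. *Quantum* 6, 862, 2022.

[KGR05] B. Kraus, N. Gisin and R. Renner. Lower and upper bounds on the secret-key rate for quantum key distribution protocols using one-way classical communication. *Phys. Rev. Lett.* 95, 080501, 2005.

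[KL17] S. Khatri and N. Lütkenhaus. Numerical evidence for bound secrecy from two-way postprocessing in quantum key distribution. *Phys. Rev. A* 95, 042320, 2017.

[KM77] J. Körner and K. Marton. Comparison of two noisy channels. In *Topics in Information Theory*, 1977.

[Kos86] H. Kosaki. Relative entropy of states: a variational expression. *J. Operator Theory* 16, 1986.

[Mau93] U. Maurer. Secret key agreement by public discussion from common information. *IEEE Trans. Inf. Theory* 39, 1993.

[MRDL09] G. O. Myhr, J. M. Renes, A. C. Doherty and N. Lütkenhaus. Symmetric extension in two-way quantum key distribution. *Phys. Rev. A* 79, 042329, 2009.

[MW99] U. Maurer and S. Wolf. Unconditionally secure key agreement and the intrinsic conditional information. *IEEE Trans. Inf. Theory* 45, 1999.

[OAI26] OpenAI. Entanglement with zero distillable secret key in local dimension ten. Preprint, github.com/openai/math, 2026.

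[Ren05] R. Renner. *Security of Quantum Key Distribution*. PhD thesis, ETH Zürich, 2005.

[Ren17] J. M. Renes. Belief propagation decoding of quantum channels by passing quantum messages. *New J. Phys.* 19, 072001, 2017.

[SP00] P. W. Shor and J. Preskill. Simple proof of security of the BB84 quantum key distribution protocol. *Phys. Rev. Lett.* 85, 441, 2000.

[Win16] A. Winter. Tight uniform continuity bounds for quantum entropies. *Commun. Math. Phys.* 347, 2016.
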